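\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\eps}{\epsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\OO}{\mathcal O}
\newcommand{\CA}{\mathcal A}
\newcommand{\tA}{\tilde{\mathcal A}}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\QS}{\operatorname{QS}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\s}{\operatorname{c}}
\newcommand{\pt}{\mathit{pt}}
\newcommand{\MUCZ}{\mu_{\scriptscriptstyle CZ}}

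\begin{document}

\title[Elliptic Orbits and the Hofer--Zehnder Conjecture]{Elliptic Orbits
and the Hofer--Zehnder Conjecture in Hamiltonian Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hofer--Zehnder conjecture on every closed, weakly monotone
symplectic manifold for Hamiltonian diffeomorphisms with at least one
non-resonant elliptic periodic orbit. If such a map has finitely many
periodic orbits, then the number of fixed points of each iterate, counted
with homological multiplicities, is the sum of the mod $2$ Betti numbers.
Nothing is assumed about the quantum homology, the other orbits, or the
non-linear terms at the elliptic orbit.

Under the same hypotheses, we show that the manifold is uniruled and has no
non-trivial finite coverings. When it is monotone, the iterates accumulate
at the identity in the spectral norm and all homologically non-trivial
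orbits have the same augmented action. We also prove that the mean indices
of a pseudo-rotation of $\CP^n$ add up to zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

This paper concerns Hamiltonian diffeomorphisms with finitely many periodic
orbits. Ginzburg and G\"urel studied them in \cite{GG:gaps} through the
action and index spectra, and recorded three expectations:
\begin{itemize}
\item such maps exist only on manifolds with many holomorphic spheres (the
Chance--McDuff conjecture);
\item on $\CP^n$, they have the least possible number of periodic orbits;
\item on a monotone manifold, their orbits share one augmented action, as
the fixed points of a torus action do.
\end{itemize}
The second statement, extended to all closed symplectic manifolds, is now
called the Hofer--Zehnder conjecture; see \cite[p.~263]{HZ}.

We show that all three phenomena occur, on any closed weakly monotone
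manifold, as soon as the map has a single elliptic orbit whose linearization
avoids certain resonances. Throughout the paper, $M$ is connected, periodic
orbits are contractible, and homology has coefficients in $\Z_2$. The
remaining conventions are in Section~\ref{sec:prelim}.

\subsection{The Hofer--Zehnder conjecture}

By Franks' theorem, \cite{Fr}, a Hamiltonian diffeomorphism of $S^2$ has two
or infinitely many periodic points. In higher dimensions one counts fixed
points with multiplicities given by the local Floer homology, setting
$$
N(\varphi_H)=\sum_{x}\dim\HF_*(H,x),
$$
where $x$ runs over the one-periodic orbits. The conjecture predicts
infinitely many periodic orbits whenever $N(\varphi_H)>\dim H_*(M)$.
Shelukhin proved it for monotone manifolds with semisimple even quantum
homology, \cite{Sh:HZ}. This was extended to the semisimple weakly monotone
case by Atallah and Lou, \cite{AL}, and to toric manifolds by Bai and Xu,
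\cite{BX:toric}. In all these works semisimplicity supplies an \emph{a
priori} bound on the boundary depth, and no such bound holds on a general
manifold. Other results in the spirit of the conjecture concern
non-contractible orbits and non-uniruled manifolds, \cite{BSWX,Su},
hyperbolic orbits, \cite{GG:hyp}, and Reeb flows, \cite{CGG:Reeb}.

We replace the condition on the manifold by a condition on one linear map.

\begin{Definition}
A periodic orbit is \emph{positively non-resonant} if its linearized return
map is symplectically conjugate to the direct sum of the rotations of $\R^2$
by $2\pi\theta_1,\ldots,2\pi\theta_n$, and
$$
k_1\theta_1+\ldots+k_n\theta_n\notin\Z
$$
for all non-negative integers $k_j$, not all zero.
\end{Definition}

An elliptic orbit with $1,\theta_1,\ldots,\theta_n$ rationally independent
has this property, and the property is inherited by iterates.

\begin{Theorem}
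\label{thm:HZ}
Let $(M^{2n},\omega)$ be a closed, weakly monotone symplectic manifold.
Assume that $\varphi_H$ has finitely many periodic orbits and that one of
them is positively non-resonant. Then
$$
N(\varphi_H^k)=\dim H_*(M)\quad\text{for all } k\geq 1 .
$$
\end{Theorem}

For instance, a non-degenerate Hamiltonian diffeomorphism with more than
$\dim H_*(M)$ fixed points and one non-resonant elliptic periodic orbit has
infinitely many periodic orbits.

\begin{Example}
Let $\varphi$ belong to a Hamiltonian torus action and have finitely many
periodic orbits. Consider the identity component of the closure of
$\{\varphi^k\}$. The maximum of a generic component of its moment map is
positively non-resonant. Thus the theorem covers all these model maps.
\end{Example}

\begin{Remark}
We do not know how to remove the elliptic orbit from the hypotheses, and
without it we make no claim about the conjecture. The proof uses non-zero
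local pair-of-pants products, and these products vanish at an orbit with a
hyperbolic direction.
\end{Remark}

\subsection{The Conley conjecture}

Recall that $M$ is \emph{geometrically uniruled} if, for every compatible
almost complex structure, a non-constant holomorphic sphere passes through
every point.

\begin{Theorem}
\label{thm:conley}
Under the hypotheses of Theorem~\ref{thm:HZ}, the manifold $M$ is
geometrically uniruled and $\pi_1(M)$ has no proper subgroup of finite
index. In particular, $H_1(M;\Z)=0$.
\end{Theorem}

So on any other closed weakly monotone manifold, a non-resonant elliptic
orbit forces infinitely many periodic orbits. This is a global counterpart
of the Birkhoff--Lewis theorem, \cite{Mo}, with no twist condition; the new
orbits need not be close to the given one. That pseudo-rotations exist only
on uniruled manifolds was proved by Bai, Shelukhin, Wilkins and Xu,
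\cite{BSWX}, following \cite{CGG:curves,CGG:Steenrod,Sh:Steenrod}. What is
new in the first assertion is that the number of orbits is only assumed to
be finite. See \cite{GG:revisited} for other cases of the Conley conjecture.

\subsection{Recurrence and the augmented action}

Let $\s_z(H)$ be the action selector associated with a quantum homology
class $z$, and let $H^{(k)}$, $k\in\Z$, be the $k$th iteration of $H$. The
spectral norm of $H^{(k)}$ is
$\gamma(H^{(k)})=\s_{[M]}(H^{(k)})+\s_{[M]}(H^{(-k)})$.

\begin{Theorem}
\label{thm:rec}
Under the hypotheses of Theorem~\ref{thm:HZ}, for every $\eps>0$ there are
arbitrarily large $m$ and invertible quantum homology classes $z$ such that
$$
\s_z\big(H^{(m)}\big)+\s_{z^{-1}}\big(H^{(-m)}\big)<\eps .
$$
If $M$ is monotone, then $\liminf_{m\to\infty}\gamma(H^{(m)})=0$.
\end{Theorem}

For pseudo-rotations of $\CP^n$, the last assertion is a theorem of Ginzburg
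and G\"urel, \cite{GG:PR}. The class $z$ plays the role that a Seidel
element has for a torus action.

By a monotone manifold we mean one with $[\omega]=2\lambda c_1(M)\neq 0$ on
$\pi_2(M)$ and $\lambda>0$. Following \cite{GG:gaps}, the normalized
augmented action of a $k$-periodic orbit is
$\tA_H(x)=\big(\CA_{H^{(k)}}(\bar x)-\lambda\Delta_{H^{(k)}}(\bar x)\big)/k$.
Here $\CA$ is the action, $\Delta$ is the mean index, and the capping
$\bar x$ is arbitrary.

\begin{Theorem}
\label{thm:aug}
Let $M$ be monotone and let $\varphi_H$ have finitely many periodic orbits.
Assume that one of them is positively non-resonant or that $M=\CP^n$. Then
$\tA_H$ takes the same value on all periodic orbits with non-zero local
Floer homology, and
\begin{equation}
\label{eq:balance}
\sum_x\sum_j\big(j-n-\Delta_H(\bar x)\big)\dim\HF_j(H,\bar x)=0,
\end{equation}
where $x$ runs over the one-periodic orbits, each with one capping.
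\end{Theorem}

The first assertion extends the theorem for $\CP^n$ from \cite{GG:gaps} in
the way suggested there; see \cite{ChGG,GG:revisited} for earlier partial
results. In the non-degenerate case, \eqref{eq:balance} says that
$\sum\Delta_H(\bar x)=\sum\MUCZ(\bar x)$. For a map of $\CP^n$ with exactly
$n+1$ periodic orbits, capped so that $\bar x_i$ carries $H_{2i}(\CP^n)$, it
says that
$$
\Delta_H(\bar x_0)+\ldots+\Delta_H(\bar x_n)=0 .
$$
Thus every pseudo-rotation of $\CP^n$ is balanced in the sense of
\cite{GG:RvsPR}, as was conjectured there; cf.\ \cite{GK}.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} lists the Floer-theoretic facts we use; the rest of
the argument is essentially linear algebra. Shelukhin's Smith-type
inequality makes the Floer differential extremely small for many iterations.
In Section~\ref{sec:elliptic} we combine this with local products of
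positive and negative iterates to show that the elliptic orbit carries a
homology class. In Section~\ref{sec:volumes} we attach two volumes to
certain summands of the quantum homology, one as a subspace and one as a
quotient. The equivariant pair-of-pants product shows that a linear function
of the iteration separates them. In Section~\ref{sec:proofs} we use the
elliptic orbit to find a summand for which the two volumes nearly agree.
Since $M$ is connected, this summand must be the whole quantum homology, and
the theorems follow.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Conventions and normed spaces}

Our conventions on actions and indices are those of \cite{GG:gaps}. A
non-degenerate maximum with small Hessian has $\MUCZ=n$, Floer homology is
graded by $\MUCZ+n$, and $\|H\|$ is the Hofer norm. We set $H^{(0)}=0$ and,
for $l<0$, let $H^{(l)}$ be the time reversal of $H^{(-l)}$.

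Let $\Lambda$ be the completed algebraic closure of the universal Novikov
field over $\Z_2$, with $|T^a|=\exp(-a)$. Let $\OO$ be the ring of series
$f=\sum_{i\geq0}c_ih^i$ with $c_i\in\Lambda$ and $c_i\to 0$, normed by
$|f|=\max|c_i|$. This is a complete principal ideal domain, its norm is
multiplicative, and
\begin{equation}
\label{eq:max}
|f(0)|\leq|f| .
\end{equation}
Let $\K$ be the completion of its field of fractions.

A \emph{normed space} over $\Lambda$ or $\K$ is a finite-dimensional space
with the maximum norm in some basis, which is then called orthonormal.
Subspaces, quotients and exterior powers are again normed spaces, and the
infimum defining a quotient norm is attained. Every linear map is diagonal
in suitable orthonormal bases; cf.\ \cite{UZ}. Consequently, for an
isomorphism $A$ between normed spaces of dimension $\rho$,
\begin{equation}
\label{eq:inverse}
|A|\leq 1\quad\Longrightarrow\quad
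1\leq |A^{-1}|\leq|{\textstyle\bigwedge^\rho} A|^{-1}.
\end{equation}
For a normed space $V$ over $\Lambda$, let $V^{(2)}$ be its extension of
scalars along the map $\Lambda\to\K$, $c\mapsto c^2$. For a linear map $A$,
the matrix of $A^{(2)}$ is obtained by squaring the entries of $A$.

Unless stated otherwise, complexes are ungraded normed spaces with
$|d|\leq1$. The non-zero diagonal entries of $d$ have absolute values
$\exp(-\beta_i)$, where $\beta_1\geq\beta_2\geq\ldots$ are the \emph{bar
lengths}. The number of bars is $(\dim V-\dim H(V))/2$. A boundary $v$ has a
primitive of norm at most $\exp(\beta_1)|v|$. We will repeatedly use the
following remark: \emph{if two chain maps are related by a homotopy $K$ and
all differentials involved have norm at most $\eta$, then the maps differ by
at most $\eta|K|$.}

\subsection{Floer complexes and products}

Let $Q=H_*(M)\otimes\Lambda$ be the quantum homology. It is a commutative
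algebra of dimension $b=\dim H_*(M)$ with unit $1=[M]$. We give it the norm
$|\cdot|_0$ in which a basis of $H_*(M)$ is orthonormal.

From now on, $H$ has finitely many periodic orbits. We use the model of the
Floer complex built on the local Floer homology; see \cite{Sh:HZ} and, for
weakly monotone manifolds, \cite{AL,Su}. To obtain it, one takes a small
non-degenerate perturbation and counts each curve with weight $T^E$, where
$E$ is computed from the actions of the unperturbed orbits. A curve either
stays near one orbit and has $E=0$, or has $E$ bounded below by a positive
constant. The acyclic parts of the local complexes are then removed by
homological perturbation, which does not increase norms. The outcome has the
following properties; see also \cite{KS,UZ}.

\begin{itemize}
\item[(F1)] For $l\neq0$ there is a complex
$V_l=\bigoplus_x\HF_*(H^{(l)},x)\otimes\Lambda$ with $|d_l|<1$. Set $V_0=Q$
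and $d_0=0$. The homology of $V_l$ is $Q$, with the induced norm
$|a|_l=\exp\s_a(H^{(l)})$. The bar lengths, extended by zeros, satisfy
$\beta_i(-l)=\beta_i(l)$ and $|\beta_i(k)-\beta_i(l)|\leq|k-l|\,\|H\|$.

\item[(F2)] There are chain maps $*\colon V_k\otimes V_l\to V_{k+l}$, for
$k,l\in\Z$, of norm at most one, which induce the quantum product. They are
associative, commutative and unital up to homotopies of norm at most one. In
particular, $|aa'|_{k+l}\leq|a|_k|a'|_l$. For $l\neq0$, the operator
$[\pt]*$ on $V_l$ has norm less than one.

\item[(F3)] Let $x$ be a one-periodic orbit with all iterates
non-degenerate. For $v\in V_l$ with $|v|\leq1$ and $l\neq 0$, let $\xi_l(v)$
be the coefficient of $x^l$ in $v$, reduced modulo scalars of absolute value
less than one. If $k$, $l$ and $k+l$ are non-zero and
$\MUCZ(\bar x^k)+\MUCZ(\bar x^l)-n=\MUCZ(\bar x^{k+l})$, then
$$
\xi_{k+l}(v*w)=\xi_k(v)\,\xi_l(w).
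$$
\end{itemize}

The last assertion of (F2) is the Ljusternik--Schnirelman inequality of
\cite{GG:gaps}; it holds because the point can be placed away from the
orbits. For positive $k$ and $l$, (F3) is the regularity of zero-energy
curves from \cite{CGG:curves}. The signs play no role, for the following
reason. The product counts solutions of $(du-X_{H_f}\otimes df)^{0,1}=0$,
where $f$ maps the pair of pants to $\R/\Z$ and has degrees $k$, $l$ and
$k+l$ on the ends. This Hamiltonian connection is flat, so the energy equals
the action difference. The only zero-energy solution with output $x^{k+l}$
is $x\circ f$. The linearized equation at $x\circ f$ is an equation of the
same type for a quadratic Hamiltonian. By the energy identity, its decaying
solutions are flat sections, and hence vanish. The index condition in (F3)
says that the linearized operator has index zero. It is therefore bijective,
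and $x\circ f$ contributes one.

\subsection{The equivariant complex}

The $\Z_2$-equivariant Floer complex and the equivariant pair-of-pants
product are due to Seidel, \cite{Se}. For the filtered statements below and
the comparison with the quantum Steenrod square, see
\cite{Sh:HZ,Sh:Steenrod,SZ,Wi} and, beyond the monotone case,
\cite{AL,BX:found,Su}. Let $l\neq 0$.

\begin{itemize}
\item[(E1)] The module $\hat V_{2l}=V_{2l}\otimes\OO$ carries a differential
$\hat d$ with $\hat d(0)=d_{2l}$. Its homology is $Q\otimes\OO$, compatibly
with evaluation at $h=0$. Furthermore,
$\sum_i\beta_i(2l)\geq2\sum_i\beta_i(l)$.

\item[(E2)] If $\dim V_{2l}=\dim V_l$, there is an isometric isomorphism of
complexes
$$
P\colon\big(V_l^{(2)},\,h^{-1}d_l^{(2)}\big)\to
\big(\hat V_{2l}\otimes_\OO\K,\,\hat d\big).
$$
In homology it is the quantum Steenrod square
$\QS\colon Q^{(2)}\to Q\otimes\K$, which does not depend on $H$ or $l$.

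\item[(E3)] In the situation of (E2), every $a\in Q$ gives an $\OO$-linear
chain map $\hat a$ of $\hat V_{2l}$ with
$$
|\hat a(0)-(a*)^2|\leq|a|_0^2\,|d_{2l}|,\qquad
|\hat aP-P(a*)^{(2)}|\leq|a|_0^2\,|d_l| .
$$
In each of these differences, the two terms agree in homology.
\end{itemize}

The coefficients lie in $\OO$ because finitely many homotopy classes of
curves occur below a given energy, and the class determines the power of
$h$. Let us explain how (E2) follows from Seidel's theorem. That theorem,
applied locally, says that the equivariant product $\mathcal P$ from the
Tate complex of $V_l\otimes V_l$ to $\hat V_{2l}\otimes\K$ is a
quasi-isomorphism modulo terms of norm less than one. In a basis adapted to
the bars, the Tate complex retracts onto $(V_l^{(2)},h^{-1}d_l^{(2)})$. Up
to terms of norm at most $|d_l|$, the inclusion sends a basis vector $v$ to
$v\otimes v$ and the projection takes the diagonal coefficients. Let $P$ be
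the restriction of $\mathcal P$. When the dimensions agree, the reduction of
$P$ is bijective, and so $P$ is an isometry.

The map $\hat a$ is the Floer-theoretic form of the operator $Q\Sigma_a$ of
Seidel and Wilkins, \cite{SW}. We describe it, since we need the estimates.
The differential $\hat d$ counts cylinders $\R\times\R/2l\Z\to M$ coupled
with gradient lines in $S^\infty$. Add the marked points $(0,t_0)$ and
$(0,t_0+l)$, which the involution exchanges, and insert at these points the
invariant Morse cycle $a\otimes a$. This count is $\hat a$. Setting $h=0$
and pulling the points apart gives a homotopy to $(a*)^2$.

The domain of $\mathcal P$ is a double cover of $\R\times\R/l\Z$, branched
at one point off the line $t=t_0$. Mark the two preimages of $(s,t_0)$ and
let $s$ run over $\R$. Each of these marked surfaces is invariant under the
involution. At one end of the family both points lie on the output, and at
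the other there is one point on each input. Hence the family gives a
homotopy between $\hat a\mathcal P$ and $\mathcal P\circ(a*)^{\otimes2}$.
Marked points change neither the equation nor the energy, and spheres
attached at them are excluded as in \cite{SW}. Thus both homotopies have
norm at most $|a|_0^2$. The retraction turns $(a*)^{\otimes 2}$ into
$(a*)^{(2)}$, exactly in homology and up to an error $|a|_0^2|d_l|$ on
chains. Since $|\hat d|=|d_l|^2$, we obtain (E3).

\section{The elliptic orbit and quantum homology}
\label{sec:elliptic}

In this section and the next we assume that
\begin{equation}
\label{eq:const}
\dim V_l\text{ is independent of } l\neq0 .
\end{equation}
By the persistence of local Floer homology, \cite{GG:local}, this holds once
$H$ is replaced by an iteration for which all periodic orbits are
one-periodic and no Floquet multiplier other than $1$ is a root of unity.

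\subsection{Deep iterations}

Let $\beta(l)$ be the length of the shortest bar of $V_l$, so that
$|d_l|=\exp(-\beta(l))$. If there are no bars, $\beta(l)=\infty$. Fix
$\alpha$ with $0<\alpha<\beta(1)$. We call $l$ \emph{deep} if
$$
\beta(l)\geq\alpha|l|\quad\text{and}\quad|l|\geq l_0 .
$$
The threshold $l_0\geq 1$ will be enlarged finitely many times in
Section~\ref{sec:volumes}. The letter $C$ denotes constants, which may
change from line to line but do not depend on the iterations or on $l_0$.

\begin{Lemma}
\label{lem:deep}
If $l$ is deep, so are $-l$ and $2l$. The deep integers contain arbitrarily
long intervals.
\end{Lemma}

\begin{proof}
By \eqref{eq:max} and (E2), $|d_{2l}|\leq|\hat d|=|d_l|^2$, i.e.,
$\beta(2l)\geq2\beta(l)$. By \eqref{eq:const}, the number of bars is the
same for all $l\neq0$. Hence (F1) gives $\beta(-l)=\beta(l)$ and
$\beta(2^a+k)\geq2^a\beta(1)-k\|H\|$ for $k\geq0$. For fixed $k$ and large
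$a$, the last number exceeds $\alpha(2^a+k)$.
\end{proof}

\subsection{Classes carried by the elliptic orbit}

Let $x$ be a one-periodic, positively non-resonant orbit. Choose the common
sign and the real lifts of the $\theta_j$ so that
$\MUCZ(\bar x^l)=n+2\sum_j\lfloor l\theta_j\rfloor$ for all $l\neq0$. The
index condition of (F3) then reads, in terms of fractional parts,
\begin{equation}
\label{eq:frac}
\{k\theta_j\}+\{l\theta_j\}<1\quad\text{for all }j .
\end{equation}
For $0<\delta<1$, set
$$
S_\delta=\big\{l\in\Z\mid 0<\{l\theta_j\}<\delta\text{ for all }j\big\}.
$$

\begin{Lemma}
\label{lem:bohr}
The set $S_\delta$ meets every sufficiently long interval in $\Z$.
\end{Lemma}

\begin{proof}
Let $G$ be the closure of $\Z\theta$ in $\R^n/\Z^n$. Its Lie algebra is the
annihilator of the lattice $\{k\in\Z^n\mid k\cdot\theta\in\Z\}$. This
lattice contains no non-zero vector with non-negative entries. Neither does
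its real span, which is a rational subspace. By convex separation, the Lie
algebra contains a vector with positive entries. Therefore $G$ meets
$(0,\delta)^n$ in a non-empty open set. The lemma follows from the
minimality of the translation by $\theta$ on $G$.
\end{proof}

It will be essential that $S_\delta$ contains integers of both signs.

\begin{Proposition}
\label{prop:xi}
For every $k\neq0$, the functional $\xi_k$ vanishes on the boundaries of
norm at most one, and so descends to $\{a\in Q\mid|a|_k\leq1\}$. There is a
class $y_k$ with $|y_k|_k=1$ and $\xi_k(y_k)=1$.
\end{Proposition}

\begin{proof}
Pick $\delta$ smaller than all the numbers $\{k\theta_j\}$ and
$1-\{k\theta_j\}$. By Lemmas~\ref{lem:deep} and~\ref{lem:bohr}, there are
arbitrarily large $m\in S_\delta$ such that $m$, $k+m$ and $k-m$ are deep.
Both pairs $(k,m)$ and $(k-m,m)$ satisfy \eqref{eq:frac}. Let $\eta_m$ be
the largest norm of the differentials in these three iterations. Then
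$\eta_m\to0$.

Suppose that $v=d_kw$ and $|v|\leq1$. The chain
$v*x^m=d(w*x^m)+w*dx^m$ has norm at most $\eta_m|w|$, which is less than one
for large $m$. By (F3), $\xi_k(v)=\xi_{k+m}(v*x^m)=0$.

Now let $v=x^{k-m}*x^m\in V_k$. Then $|v|\leq1$, $\xi_k(v)=1$ and
$|dv|\leq\eta_m$. The boundary $dv$ has a primitive $w$ with
$|w|\leq\eta_m\exp\beta_1(k)$, and this is less than one for large $m$. Take
for $y_k$ the class of the cycle $v+w$. Its norm is exactly one, because
$\xi_k$ vanishes on classes of smaller norm.
\end{proof}

\section{Volumes of summands}
\label{sec:volumes}

The elliptic orbit is not used in this section.

\subsection{Tight idempotents}

Write $Q=\bigoplus_ie_iQ$ as a sum of local algebras with units $e_i$ and
characters $\chi_i\colon Q\to\Lambda$. Fix a power of two $s\geq b$. As the
characteristic is two,
\begin{equation}
\label{eq:power}
a^s=\sum_i\chi_i(a)^se_i\quad\text{for all }a\in Q .
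\end{equation}
As in \cite{EP}, subadditivity and the inequality
$|e_i|_0\leq|e_i|_l|e_i|_{-l}$ give finite limits
$$
\zeta_i^\pm=\lim_{l\to+\infty}\frac{\log|e_i|_{\pm l}}{l},
\qquad\zeta_i^++\zeta_i^-\geq0 .
$$
Apply (F2) to the identity $\chi_i(a)^{Ns}e_i=e_ia^{Ns}$ and let
$N\to\infty$. This yields
\begin{equation}
\label{eq:eigen}
|\chi_i(a)|\leq\exp(-l\zeta_i^\pm)\,|a|_{\pm l}\quad\text{for }l>0 .
\end{equation}

We call $e_i$ \emph{tight} if $\zeta_i^++\zeta_i^-=0$, and then write
$\zeta_i=\zeta_i^+$. In this case $\log|e_i|_l=l\zeta_i+o(|l|)$ for both
signs of $l$. A \emph{tight idempotent} is a non-empty sum
$e=\sum_{i\in I}e_i$ of tight $e_i$. There are finitely many of them. Fix
one and set
$$
W=eQ,\qquad\rho=\dim W,\qquad\sigma=\sum_{i\in I}\zeta_i\dim e_iQ .
$$

\begin{Lemma}
\label{lem:pi}
For deep $l$, there is an idempotent chain map $\pi_l$ of $V_l$ which
induces multiplication by $e$ and satisfies $|\pi_l-e*|\leq C|d_l|$.
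Moreover, $d_l\pi_l=0$. If $e=1$, then $\pi_l$ is the identity and $d_l=0$.
\end{Lemma}

\begin{proof}
Let $E=e*$. By (F2), $|E^2-E|\leq C|d_l|$, which is less than one if $l_0$
is large. Since $E^{2^{j+1}}-E^{2^j}=(E^2-E)^{2^j}$, the maps $E^{2^j}$
converge. Their limit $\pi_l$ has the first two properties. If $e=1$, then
$\mathrm{id}-\pi_l$ is an idempotent of norm less than one, and hence zero.

To prove that $d_l\pi_l=0$ we factor through $V_0$, as Kislev and Shelukhin
do in \cite{KS}. For $i\in I$, choose cycles $u\in V_l$ and $u'\in V_{-l}$
of least norm representing $e_i$. Then $u*u'=e_i$, and
$|u||u'|=\exp o(|l|)$ by tightness. For any $v\in V_l$ we have
$u'*dv=d_0(u'*v)=0$. By associativity, $e_i*dv$ is therefore the boundary of
a chain of norm at most $|u||u'||dv|$. Thus, for large $l_0$,
$$
|E\,dv|\leq\exp\big(-\alpha|l|+o(|l|)\big)|dv|\leq|dv|/2 .
$$
If $v\in\im\pi_l$, then $dv\in\im\pi_l$ and $|E\,dv|=|dv|$. Hence $dv=0$.
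\end{proof}

Set $\pi_0=e*$. For $l$ deep or zero, passing to homology identifies
$\im\pi_l$ with $W$. Let $\iota_l\colon W\to V_l$ and $p_l\colon V_l\to W$
be the resulting inclusion and projection. They give two norms on $W$:
$$
|w|_l^+=|\iota_lw|,\qquad|w|_l^-=\min\{|v|\mid p_lv=w\}.
$$
Since $|\pi_l|\leq C$,
\begin{equation}
\label{eq:compare}
|w|_l^-\leq|w|_l\leq|w|_l^+\leq C|w|_l^- .
\end{equation}

\begin{Remark}
\label{rmk:close}
Let $\pi$ and $\pi'$ be idempotent chain maps which agree in homology and
satisfy $|\pi-\pi'|<1$. Then $U=\mathrm{id}+\pi+\pi'$ is an isometric chain
map, it induces the identity in homology, and $U\pi'=\pi U$. Thus $d\pi=0$
implies $d\pi'=0$, and then $\pi$ and $\pi'$ define the same two norms.
\end{Remark}

Fix a power of two $r\geq 2$ with $r\alpha\geq\|H\|+\alpha$.

\begin{Lemma}
\label{lem:prod}
Let $z,w\in W$.
\begin{itemize}
\item[(a)] If each of $k$, $l$ and $k+l$ is deep or zero, then
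$|zw|^+_{k+l}\leq|z|^+_k\,|w|^-_l$.
\item[(b)] If $k$ is deep and $|z|_k\leq1$, then $|z^r|^+_{rk}\leq1$.
\end{itemize}
\end{Lemma}

\begin{proof}
Write $\approx$ for equality up to a chain of norm at most
$C\exp(-\alpha l_0)$, and take $l_0$ so large that these errors are less
than one.

(a) We may assume that $u=\iota_kz$ has norm one and that $w=p_lv$ with
$|v|=1$. By (F2) and Lemma~\ref{lem:pi},
$$
\iota_{k+l}(zw)=\pi_{k+l}(u*\pi_lv)\approx e*\big(u*(e*v)\big)
\approx(e*u)*v\approx u*v,
$$
and $|u*v|\leq1$.

(b) Represent $z$ and $z^{r-1}$ by cycles $u\in V_k$ and $v\in V_{(r-1)k}$
of norm at most one. The cycle $u+\pi_ku$ is a boundary. By (F1), it has a
primitive $c$ with $|c|\leq C\exp(|k|\,\|H\|)$. As $rk$ is deep, the choice
of $r$ gives $(u+\pi_ku)*v=d_{rk}(c*v)\approx0$. Therefore
$$
\iota_{rk}(z^r)=\pi_{rk}(\pi_ku*v)\approx e*(\pi_ku*v)
\approx(e*\pi_ku)*v\approx\pi_ku*v\approx u*v .
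$$
The differential of $V_{(r-1)k}$ does not enter these errors, because $v$ is
a cycle.
\end{proof}

\subsection{The doubling inequalities}

Fix a generator $\vol$ of $\bigwedge^\rho W$ and set
$$
D^\pm(l)=\log|\vol|_l^\pm .
$$
Use an orthonormal basis of $V_l$ and a basis of $W$ with exterior product
$\vol$. Then $\exp D^+(l)$ is the largest absolute value of a
$\rho\times\rho$ minor of $\iota_l$, and $\exp(-D^-(l))$ is the largest
absolute value of such a minor of $p_l$. The next result is the key to all
our theorems. What matters is that the same constant occurs on both sides.

\begin{Proposition}
\label{prop:volume}
There is a constant $\kappa$ such that, for all deep $l$,
$$
D^-(l)\leq\kappa+\sigma l\leq D^+(l).
$$
\end{Proposition}

\begin{proof}
By (E2) and (E3), $|\hat e^2-\hat e|\leq C|d_l|$. For large $l_0$ we thus
obtain, as in Lemma~\ref{lem:pi}, an idempotent chain map
$\hat\pi=\lim\hat e^{2^j}$ of $\hat V_{2l}$. It is defined over $\OO$, and
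$$
|\hat\pi(0)-\pi_{2l}|<1,\qquad|\hat\pi-P\pi_l^{(2)}P^{-1}|<1 .
$$
In both pairs the two maps agree in homology, so Remark~\ref{rmk:close}
applies. In particular, $\hat d\hat\pi=0$.

Hence $\im\hat\pi$ is identified with the image $\hat W$ of the projector
$\QS\circ\, e^{(2)}\circ\QS^{-1}$ on $Q\otimes\OO$. This is a free
$\OO$-module of rank $\rho$ which reduces to $W$ at $h=0$ and \emph{does not
depend on $l$}. Fix a basis of $\hat W$ whose exterior product
$\widehat\vol$ reduces to $\vol$. Define $g\in\K$ and $\kappa$ by
$$
({\textstyle\bigwedge^\rho}\QS)(\vol^{(2)})=g\,\widehat\vol,
\qquad\kappa=\log|g| .
$$

Let $\hat\iota\colon\hat W\to\hat V_{2l}$ and
$\hat p\colon\hat V_{2l}\to\hat W$ be the inclusion and projection. They
define two norms on $\hat W\otimes\K$; let $\hat D^\pm$ be the logarithms of
the corresponding norms of $\widehat\vol$. Since $P$ is an isometry,
Remark~\ref{rmk:close} shows that $\QS$ is an isometry from
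$(W,|\cdot|_l^\pm)^{(2)}$ to $\hat W\otimes\K$ with the respective norm.
Thus
$$
\hat D^\pm=2D^\pm(l)-\kappa .
$$
On the other hand, the minors of $\hat\iota$ and $\hat p$ lie in $\OO$. By
Remark~\ref{rmk:close}, their values at $h=0$ compute $D^\pm(2l)$. So
\eqref{eq:max} gives $D^+(2l)\leq\hat D^+$ and $D^-(2l)\geq\hat D^-$, i.e.,
\begin{equation}
\label{eq:doubling}
D^+(2l)-\kappa\leq2\big(D^+(l)-\kappa\big),\qquad
D^-(2l)-\kappa\geq2\big(D^-(l)-\kappa\big).
\end{equation}

It remains to determine the growth of $D^\pm$. For $w\in e_iQ$, (F2) gives
$$
|w|_0/|e_i|_{-l}\leq|w|_l\leq|w|_0\,|e_i|_l,
$$
and the projection onto $e_iQ$ has norm at most $|e_i|_0$ with respect to
$|\cdot|_l$. By tightness and \eqref{eq:compare}, it follows that
$D^\pm(l)=\sigma l+o(|l|)$. Now iterate \eqref{eq:doubling} $j$ times,
divide by $2^j$ and let $j\to\infty$.
\end{proof}

The same construction replaces the error $o(|l|)$ by a constant.

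\begin{Proposition}
\label{prop:bounded}
If $e_i$ is tight and $l$ is deep, then $|e_i|_{sl}\leq C\exp(sl\zeta_i)$.
\end{Proposition}

\begin{proof}
Take $e=e_i$ and keep the notation of the previous proof. For a functional
$\psi$ on $W$, let $|\psi|_l^*=|\psi\circ p_l|$ be its norm with respect to
$|\cdot|_l^-$. Set $\chi=\chi_i|_W$. Choose $f\in\K$ so that
$f\cdot\chi^{(2)}\circ\QS^{-1}$ is $\OO$-valued on $\hat W$ and has a
non-zero value $\chi'$ at $h=0$. This is possible because the matrix of
$\QS$ has entries in $\OO$. Neither $f$ nor $\chi'$ depends on $l$.
Composing with $\hat p$ and applying \eqref{eq:max}, we get
$$
|\chi'|^*_{2l}\leq|f|\,\big(|\chi|_l^*\big)^2 .
$$

The maximal ideal of $W$ is nilpotent. Hence the $W$-submodule of $W^*$
generated by $\chi'$ contains a non-zero functional annihilated by this
ideal, and such a functional is a multiple of $\chi$. In other words,
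$\chi(w)=\chi'(aw)$ for a fixed $a\in W$. By (F2) and \eqref{eq:compare},
$|\chi|^*_{2l}\leq C|\chi'|^*_{2l}$. Thus, for a suitable $C$,
$$
C|\chi|^*_{2l}\leq\big(C|\chi|_l^*\big)^2 .
$$
Since $\chi(e_i)=1$, we also have $|\chi|^*_k\geq1/|e_i|_k$ for deep $k$.
Taking $k=2^jl$ and letting $j\to\infty$, we conclude that
$C|\chi|_l^*\geq\exp(-l\zeta_i)$. So there is $w\in W$ with $\chi(w)=1$ and
$|w|_l\leq C\exp(l\zeta_i)$. By \eqref{eq:power}, $w^s=e_i$, and the
proposition follows from (F2).
\end{proof}

\begin{Remark}
\label{rmk:nobars}
If $e=1$ and $d_l=0$ for all $l$, then all the error terms above vanish, and
Proposition~\ref{prop:volume} holds for every $l\neq0$.
\end{Remark}

\section{Proofs of the main results}
\label{sec:proofs}

\subsection{An almost isometric class}

In this subsection, \eqref{eq:const} holds and $x$ is a one-periodic,
positively non-resonant orbit.

\begin{Lemma}
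\label{lem:z}
Let $\eps>0$ and $0<\delta<1$. There are an arbitrarily large deep
$m\in S_\delta$, a tight idempotent $e$ and an invertible element $z$ of
$W=eQ$ such that
$$
|z|_m^+\leq1\quad\text{and}\quad\log|\det z|+\sigma m\geq-\eps .
$$
Here $\det z$ is the determinant of multiplication by $z$ on $W$.
\end{Lemma}

\begin{proof}
Let $J$ be a power of two, to be specified in terms of $\eps$. By
Lemmas~\ref{lem:deep} and~\ref{lem:bohr}, there is an arbitrarily large deep
$l\in S_{\delta/(rsJ)}$. Set $k=sl$.

\emph{Step 1: removing the summands that are not tight.} Let
$\delta'<\min_j\{l\theta_j\}$, and let $L$ be a large positive integer with
$-L\in S_{\delta'}$. Using Proposition~\ref{prop:xi}, set
$$
y=y_{l+L}\,y_{-L}.
$$
The pair $(l+L,-L)$ satisfies \eqref{eq:frac}. Hence $|y|_l\leq1$ and
$\xi_l(y)=1$. By \eqref{eq:eigen},
$$
|\chi_i(y)|\leq\exp\big(-l\zeta_i^+-L(\zeta_i^++\zeta_i^-)\big).
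$$
Keeping $l$ fixed, take $L$ so large that $|\chi_i(y)^se_i|_k<1$ whenever
$e_i$ is not tight. Remove these terms from the expansion \eqref{eq:power}
of $y^s$. What is left is a class
$$
w=\sum_{e_i\text{ tight}}c_ie_i\quad\text{with}\quad|w|_k\leq1,\quad
\xi_k(w)=\xi_k(y^s)=1 .
$$
By (F3) and the choice of $l$, we have $\xi_{jk}(w^j)=1$, and so
$|w^j|_{jk}=1$, for all $1\leq j\leq J$. In particular, some $e_i$ is tight.

\emph{Step 2: removing the summands on which $w$ is small.} For tight $e_i$,
put $\nu_i=-\log|c_i|-k\zeta_i$. By \eqref{eq:eigen},
$\nu_i\in[0,\infty]$. By Proposition~\ref{prop:bounded}, there is a constant
$B>0$, independent of $J$ and $l$, such that
\begin{equation}
\label{eq:decay}
|c_i^je_i|_{jk}\leq\exp(B-j\nu_i)
\end{equation}
for every power of two $j$. Since $|w^J|_{Jk}=1$, we get
$\min\nu_i\leq B/J$.

Set $\eps'=\eps/(rb)$; we may assume that $\eps'<B$. For each $i$, the
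condition $\eps'<j\nu_i\leq B$ holds for at most
$R=\lceil\log_2(B/\eps')\rceil$ powers of two $j$. Hence, for some
$j\in\{1,2,4,\ldots,2^{bR}\}$, it holds for no $i$. We now specify that
$J\geq2^{bR}B/\eps'$. Then the set $I=\{i\mid j\nu_i\leq\eps'\}$ is not
empty. By \eqref{eq:decay}, the terms of $w^j$ with $i\notin I$ have norm
less than one, and therefore
$\big|\sum_{i\in I}c_i^je_i\big|_{jk}\leq1$. Set
$$
e=\sum_{i\in I}e_i,\qquad z=\sum_{i\in I}c_i^{rj}e_i,\qquad m=rjk .
$$
The integer $m$ is deep and lies in $S_\delta$. By Lemma~\ref{lem:prod}(b),
$|z|_m^+\leq1$. Finally,
\[
\log|\det z|+\sigma m=-\sum_{i\in I}rj\nu_i\dim e_iQ\geq-\eps .\qedhere
\]
\end{proof}

\begin{Proposition}
\label{prop:main}
If $\eps$ is small enough, then $e=1$ in Lemma~\ref{lem:z}, and
\begin{equation}
\label{eq:final}
|z|_m\leq1,\qquad|z^{-1}|_{-m}\leq\exp(2\eps).
\end{equation}
\end{Proposition}

\begin{proof}
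Consider the maps
$$
(W,|\cdot|^-_{-m})\xrightarrow{\ z\ }(W,|\cdot|_0^+)
\xrightarrow{\ \mathrm{id}\ }(W,|\cdot|_0^-)
\xrightarrow{\ z\ }(W,|\cdot|_m^+).
$$
By Lemma~\ref{lem:prod}(a) and \eqref{eq:compare}, each has norm at most
one. By Proposition~\ref{prop:volume}, the logarithm of the norm of the top
exterior power of their composition is
$$
2\log|\det z|+D^+(m)-D^-(-m)\geq2\log|\det z|+2\sigma m\geq-2\eps .
$$
The same lower bound then holds for each of the three maps. By
\eqref{eq:inverse}, their inverses have norm at most $\exp(2\eps)$.

Apply this to the middle map and the vector $e$. Since
$|e|_0^-\leq|1|_0=1$, we obtain
$$
|e|_0\leq\exp(2\eps).
$$
We claim that every idempotent $e\neq0,1$ has $|e|_0>1$. Indeed, the unit
ball of $Q$ modulo the elements of norm less than one is the ordinary
intersection ring of $M$, which is local because $M$ is connected. So if
$|e|_0\leq1$, one of the idempotents $e$ and $1-e$ has norm less than one,
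and hence vanishes. As $Q$ has finitely many idempotents, $e=1$ for small
$\eps$.

For $e=1$ the norms $|\cdot|_l^\pm$ coincide with $|\cdot|_l$. The bound on
the inverse of the first map, applied to the unit, gives \eqref{eq:final}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:HZ} and \ref{thm:rec}}

Choose $k_0$ so that $H^{(k_0)}$ satisfies \eqref{eq:const} and the elliptic
orbit is $k_0$-periodic. We apply Proposition~\ref{prop:main} to
$H^{(k_0)}$.

\begin{proof}[Proof of Theorem \ref{thm:HZ}]
By Proposition~\ref{prop:main}, the unit is a tight idempotent. By
Lemma~\ref{lem:pi}, the deep iterations of $H^{(k_0)}$ have no bars, and by
\eqref{eq:const} neither do the other iterations of $H^{(k_0)}$.

We return to $H$ and finish as in \cite{Sh:HZ}. Since $\beta_1(l)=0$
whenever $k_0$ divides $l$, the sequence $\beta_1(l)$ is bounded by (F1).
The number of bars is bounded too, because $\dim V_l$ takes finitely many
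values, \cite{GG:local}. By (E1),
$$
2^j\sum_i\beta_i(l)\leq\sum_i\beta_i(2^jl)\leq C\quad\text{for all }j .
$$
Hence $d_l=0$ and $\dim V_l=b$ for every $l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rec}]
The first assertion is \eqref{eq:final}. Let $M$ be monotone with minimal
Chern number $N$. The complexes and products are then extensions of scalars
of $\Z$-graded ones over $\Z_2[q,q^{-1}]$, where $\deg q=2N$ and
$|q|=\exp(2N\lambda)$. Call a class \emph{homogeneous} if it is a
$\Lambda$-multiple of an element of pure degree in $H_*(M)[q,q^{-1}]$. Up to
scalars there are finitely many such classes. Thus the invertible ones form,
modulo scalars, a finite group. Let $N_0$ be its order.

The cycle constructed in Proposition~\ref{prop:xi} can be taken in the
graded complex. Then the classes $y_k$ are homogeneous, and so is the class
$y$ in the proof of Lemma~\ref{lem:z}. Since $e=1$, no terms were removed in
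that proof, and $z$ is a power of $y$. Hence $z^{N_0}$ is a scalar. By (F2)
and \eqref{eq:final}, $\gamma(H^{(k_0N_0m)})\leq2N_0\eps$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:conley}}

We now know that $d_l=0$ for all $l$ and that every $e_i$ is tight.

\emph{Holomorphic spheres.} This part is a version of the argument from
\cite{BSWX,Sh:Steenrod}. Suppose that, for some almost complex structure, no
non-constant holomorphic sphere passes through some point. Let $\chi(a)$ be
the coefficient of $[M]$ in $a$. By Gromov compactness, only constant curves
contribute to invariants with a point constraint. Therefore
$[\pt]\,a=\chi(a)[\pt]$, the functional $\chi$ is one of the characters
$\chi_i$, and $\chi\circ\QS=\chi^{(2)}$.

Let $|\chi|_l^*$ be the norm of $\chi$ with respect to $|\cdot|_l$. By (E1),
(E2) and \eqref{eq:max}, $|\chi|^*_{2l}\leq(|\chi|^*_l)^2$. As in the proof
of Proposition~\ref{prop:bounded}, it follows that
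$|\chi|_l^*\geq\exp(-l\zeta_i)$ for all $l\neq0$. Hence there are classes
$a_\pm$ with $|a_\pm|_{\pm1}=1$ and $|\chi(a_+a_-)|\geq1$. By (F2),
$$
1\leq\big|[\pt]\,a_+a_-\big|_0\leq\big|[\pt]\,a_+\big|_1<1,
$$
a contradiction.

\emph{Finite coverings.} Suppose that $M$ has a connected finite covering of
degree greater than one. The lift of $H$ again satisfies the hypotheses of
Theorem~\ref{thm:HZ}. After passing to the covering and to an iteration, we
may assume that \eqref{eq:const} holds and that there are two distinct,
positively non-resonant, one-periodic orbits $x'$ and $x''$ with the same
numbers $\theta_j$. Let $\xi'$ and $\xi''$ be their functionals.

Take $z$ and $m$ from Proposition~\ref{prop:main} with $\delta=1/(2n+1)$.
Let $y'_m$ and $y''_m$ be the classes constructed in
Proposition~\ref{prop:xi}. That construction and (F3) give
$\xi''_m(y'_m)=\xi'_m(y''_m)=0$. Choose $a=c'y'_m+c''y''_m$ with
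$\max\{|c'|,|c''|\}=1$ so that the coefficient of $[M]$ in $az^{-1}$
vanishes. One of $\xi'_m(a)$ and $\xi''_m(a)$ is non-zero, and so
$|a^{2n+1}|_{(2n+1)m}=1$ by (F3).

On the other hand, $|az^{-1}|_0\leq\exp(2\eps)$, and the intersection
product of $2n+1$ classes from $H_{*<2n}(M)$ is zero. Let $\hbar>0$ be a
lower bound for the areas of the non-constant spheres contributing to the
quantum product. Then
$$
|a^{2n+1}|_{(2n+1)m}\leq\big|(az^{-1})^{2n+1}\big|_0\,|z|_m^{2n+1}
\leq\exp\big(2(2n+1)\eps-\hbar\big).
$$
For small $\eps$ this is less than one, a contradiction. Finally,
$H_1(M;\Z)$ is a finitely generated abelian group with no proper subgroup of
finite index, and hence is zero. \qed

\subsection{Proof of Theorem \ref{thm:aug}}

In both cases $\gamma(H^{(l)})=o(l)$. This follows from subadditivity and
Theorem~\ref{thm:rec} or, on $\CP^n$, from the boundedness of $\gamma$,
\cite{EP}. For $a\neq0$ we have
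$|a|_0/|1|_{-l}\leq|a|_l\leq|a|_0|1|_l$. Hence there is a number $\zeta$
such that
\begin{equation}
\label{eq:zeta}
\s_a(H^{(l)})=l\zeta+o(|l|)\quad\text{for every }a\neq0 .
\end{equation}
In particular, the unit is tight, with $\sigma=b\zeta$. The proof of
Theorem~\ref{thm:HZ} used only this tightness, so $d_l=0$ for all $l$.
Therefore a non-zero element of $\HF_j(H^{(l)},\bar x)$ is a quantum
homology class $a$ of degree $j$ with
$\s_a(H^{(l)})=\CA_{H^{(l)}}(\bar x)$.

Let $x$ have non-zero local Floer homology. By \cite{GG:local}, so do
infinitely many of its iterates. Cap such an iterate, of period $l$, so that
its local homology contains a non-zero class $a$ of degree in $[0,2N)$.
There are finitely many possibilities for $a$. The mean index differs from
$\deg a$ by at most $2n$, and thus $\s_a(H^{(l)})=l\tA_H(x)+O(1)$. By
\eqref{eq:zeta}, $\tA_H(x)=\zeta$.

To prove \eqref{eq:balance}, let $\vol$ be the exterior product of a basis
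of $H_*(M)$. Modulo terms of norm less than one, $\QS$ is the total Steenrod
square, which is triangular with powers of $h$ on the diagonal. Hence
$\kappa=0$. As $D^+=D^-$, Proposition~\ref{prop:volume} and
Remark~\ref{rmk:nobars} give
$$
\log|\vol|_1=b\zeta .
$$
Let $a_1,\ldots,a_b$ be the union of bases of pure degree of the groups
$\HF_*(H,\bar x)$, and let $\bar x_\nu$ be the orbit of $a_\nu$. These
classes form an orthogonal basis of $(Q,|\cdot|_1)$. By Poincar\'e duality,
the degrees of a basis of $H_*(M)$ add up to $bn$. Hence
$a_1\wedge\ldots\wedge a_b=q^t\vol$ with $2Nt=\sum_\nu(\deg a_\nu-n)$. Taking
$\log|\cdot|_1$ of both sides, we obtain
$$
\sum_\nu\big(\zeta+\lambda\Delta_H(\bar x_\nu)\big)
=\lambda\sum_\nu(\deg a_\nu-n)+b\zeta,
$$
which is \eqref{eq:balance}. \qed

\begin{thebibliography}{BSWX}

\bibitem[AL]{AL} M. Atallah, H. Lou, On the Hofer--Zehnder conjecture for
semipositive symplectic manifolds, arXiv:2309.13791.

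\bibitem[BSWX]{BSWX} S. Bai, E. Shelukhin, N. Wilkins, G. Xu, Quantum
Steenrod powers and Hamiltonian maps, arXiv:2607.25960.

\bibitem[BX1]{BX:toric} S. Bai, G. Xu, Franks' dichotomy for toric
manifolds, Hofer--Zehnder conjecture, and pseudo-rotations beyond spheres,
arXiv:2309.07991.

\bibitem[BX2]{BX:found} S. Bai, G. Xu, Integral Hamiltonian Floer theory:
Foundations, arXiv:2606.15847.

\bibitem[ChGG]{ChGG} M. Chance, V.L. Ginzburg, B.Z. G\"urel, Action-index
relations for perfect Hamiltonian diffeomorphisms, \emph{J. Symplectic
Geom.} \textbf{11} (2013).

\bibitem[\c{C}GG1]{CGG:curves} E. \c{C}ineli, V.L. Ginzburg, B.Z. G\"urel,
Pseudo-rotations and holomorphic curves, \emph{Selecta Math.} \textbf{26}
(2020).

\bibitem[\c{C}GG2]{CGG:Steenrod} E. \c{C}ineli, V.L. Ginzburg, B.Z. G\"urel,
From pseudo-rotations to holomorphic curves via quantum Steenrod squares,
\emph{Int. Math. Res. Not.} (2022).

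\bibitem[\c{C}GG3]{CGG:Reeb} E. \c{C}ineli, V.L. Ginzburg, B.Z. G\"urel, On
the Hofer--Zehnder conjecture for Reeb flows without symmetry,
arXiv:2611.17542.

\bibitem[EP]{EP} M. Entov, L. Polterovich, Calabi quasimorphism and quantum
homology, \emph{Int. Math. Res. Not.} (2003).

\bibitem[Fr]{Fr} J. Franks, Geodesics on $S^2$ and periodic points of
annulus homeomorphisms, \emph{Invent. Math.} \textbf{108} (1992).

\bibitem[GG1]{GG:gaps} V.L. Ginzburg, B.Z. G\"urel, Action and index spectra
and periodic orbits in Hamiltonian dynamics, \emph{Geom. Topol.} \textbf{13}
(2009).

\bibitem[GG2]{GG:local} V.L. Ginzburg, B.Z. G\"urel, Local Floer homology
and the action gap, \emph{J. Symplectic Geom.} \textbf{8} (2010).

\bibitem[GG3]{GG:hyp} V.L. Ginzburg, B.Z. G\"urel, Hyperbolic fixed points
and periodic orbits of Hamiltonian diffeomorphisms, \emph{Duke Math. J.}
\textbf{163} (2014).

\bibitem[GG4]{GG:PR} V.L. Ginzburg, B.Z. G\"urel, Hamiltonian
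pseudo-rotations of projective spaces, \emph{Invent. Math.} \textbf{214}
(2018).

\bibitem[GG5]{GG:revisited} V.L. Ginzburg, B.Z. G\"urel, Conley conjecture
revisited, \emph{Int. Math. Res. Not.} (2019).

\bibitem[GG6]{GG:RvsPR} V.L. Ginzburg, B.Z. G\"urel, Pseudo-rotations vs.\
rotations, \emph{J. London Math. Soc.} \textbf{106} (2022).

\bibitem[GK]{GK} V.L. Ginzburg, E. Kerman, Homological resonances for
Hamiltonian diffeomorphisms and Reeb flows, \emph{Int. Math. Res. Not.}
(2010).

\bibitem[HZ]{HZ} H. Hofer, E. Zehnder, \emph{Symplectic Invariants and
Hamiltonian Dynamics}, Birkh\"auser, 1994.

\bibitem[KS]{KS} A. Kislev, E. Shelukhin, Bounds on spectral norms and
barcodes, \emph{Geom. Topol.} \textbf{25} (2021).

\bibitem[Mo]{Mo} J. Moser, Proof of a generalized form of a fixed point
theorem due to G.D. Birkhoff, in \emph{Geometry and Topology}, Lecture Notes
in Math.\ 597, Springer, 1977.

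\bibitem[Se]{Se} P. Seidel, The equivariant pair-of-pants product in fixed
point Floer cohomology, \emph{Geom. Funct. Anal.} \textbf{25} (2015).

\bibitem[SW]{SW} P. Seidel, N. Wilkins, Covariant constancy of quantum
Steenrod operations, \emph{J. Fixed Point Theory Appl.} \textbf{24} (2022).

\bibitem[Sh1]{Sh:HZ} E. Shelukhin, On the Hofer--Zehnder conjecture,
\emph{Ann. of Math.} \textbf{195} (2022).

\bibitem[Sh2]{Sh:Steenrod} E. Shelukhin, Pseudo-rotations and Steenrod
squares revisited, \emph{Math. Res. Lett.} \textbf{28} (2021).

\bibitem[SZ]{SZ} E. Shelukhin, J. Zhao, The $\Z/p\Z$-equivariant
product-isomorphism in fixed point Floer cohomology, \emph{J. Symplectic
Geom.} \textbf{19} (2021).

\bibitem[Su]{Su} Y. Sugimoto, On the Hofer--Zehnder conjecture for
non-contractible periodic orbits in Hamiltonian dynamics, arXiv:2102.05273.

\bibitem[UZ]{UZ} M. Usher, J. Zhang, Persistent homology and Floer--Novikov
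theory, \emph{Geom. Topol.} \textbf{20} (2016).

\bibitem[Wi]{Wi} N. Wilkins, Quantum Steenrod squares and the equivariant
pair-of-pants in symplectic cohomology, arXiv:1810.02738.

\end{thebibliography}

\end{document}
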